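\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{asm}[lem]{Assumption}
\newcommand{\G}[1]{\Gamma\langle #1\rangle}
\newcommand{\M}[1]{\mathsf{M}\langle #1\rangle}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Cl}{\mathcal{C}_{\mathrm{loc}}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{The boundary Harnack principle for strongly local nonlinear Dirichlet structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the scale-invariant boundary Harnack principle on uniform domains for strongly local $p$-homogeneous structures, for every $p\in(1,\infty)$, under volume doubling, a Poincar\'e inequality and a generalized capacity condition. In particular, the principle holds for the $p$-Laplacian in every non-tangentially accessible domain of $\R^n$, for quasilinear equations with measurable coefficients, and for the $p$-energy forms on the Sierpi\'nski carpet. We deduce it from a bound for the quotient of a subharmonic and a superharmonic function which is valid on an arbitrary open set. The proof uses only the calculus of energy measures and does not linearize the equation. An example shows that, in this generality, the quotient need not have boundary limits.
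\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the boundary behavior of positive harmonic functions of nonlinear energies. The model is the energy $\int|\nabla f|^p\dd x$ with $p\in(1,\infty)$, whose harmonic functions solve $\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0$. The \emph{boundary Harnack principle} for a domain $\Omega$ asserts that
\begin{equation}\label{eq:BHP}
\frac{v(x)}{u(x)}\le C\,\frac{v(y)}{u(y)}\qquad(x,y\in\Omega\cap B(\xi,r))
\end{equation}
whenever $\xi\in\partial\Omega$ and $u,v$ are positive harmonic functions on $\Omega\cap B(\xi,Cr)$ that vanish on $\partial\Omega\cap B(\xi,Cr)$. The constant may not depend on $u,v,\xi$ or $r$.

For linear equations, \eqref{eq:BHP} is a basic tool of potential theory. It was proved for Lipschitz domains in \cite{Anc,Dah,Wu}, for measurable coefficients in \cite{CFMS}, for non-tangentially accessible (NTA) domains by Jerison and Kenig~\cite{JK}, and for uniform domains by Aikawa~\cite{Aik}; see also \cite{BaBu,DS}. It was later extended to strongly local Dirichlet forms, including those on fractals \cite{GS,Lie,BM}.

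For $p\ne2$, the difference of two solutions is not a solution, and these proofs break down. The Carleson estimate, a standard first step, holds in metric spaces~\cite{AS}. The principle itself was obtained for $C^{1,1}$ domains in \cite{AKSZ} and for planar quasidisks in \cite{BL}. Lewis and Nystr\"om proved it for Lipschitz domains \cite{LN1,LN2}, and their method extends to sufficiently flat Reifenberg boundaries \cite{LLN,LN3}. That method rests on the estimate $|\nabla u|\asymp u/d(\cdot,\partial\Omega)$, which makes the linearized equation locally uniformly elliptic. It needs a graph structure or flatness of the boundary, and some regularity of the coefficients. To our knowledge, \eqref{eq:BHP} has remained open for the $p$-Laplacian in NTA domains of $\R^n$ with $n\ge3$, for measurable coefficients even in a half-space of $\R^n$, and for $p$-energies on fractals.

On fractals, the role of $|\nabla f|^p\dd x$ is played by an energy measure $\G f$. Such measures were constructed on the Sierpi\'nski carpet by Murugan and Shimizu~\cite{MS}. Sasaya~\cite{Sas1,Sas2} constructed them for general nonlinear Dirichlet structures and proved their locality and chain rules.

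We show that this first-order calculus is enough for \eqref{eq:BHP}. Under the standard hypotheses of analysis on fractals and metric spaces, we prove the boundary Harnack principle on every uniform domain, with no condition on its complement (Theorem~\ref{thm:main2}). This settles the three cases mentioned above. It also shows that, up to a bounded density, the $p$-harmonic measure of a uniform domain does not depend on the function used to define it. The main step is the estimate
\begin{equation}\label{eq:intro}
\sup_{U\cap B}\frac vu\le C\left(\frac1{m(B)}\int_Uv^\gamma\dd m\right)^{1/\gamma}\left(\frac1{m(B)}\int_Uu^{-\gamma}\dd m\right)^{1/\gamma}
\end{equation}
of Theorem~\ref{thm:main1}. Here $B$ is a ball, $U$ is an \emph{arbitrary} open subset of $4B$, $u>0$ is superharmonic, and $v\ge0$ is subharmonic and vanishes on $\partial U\cap4B$. The geometry of a domain is used only to bound the two integrals.

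The idea behind \eqref{eq:intro} is easiest to see for the $p$-Laplacian with $p\ge2$. Let $w=(v-\lambda u)^+$ and let $\phi$ be a cutoff function. Testing both inequalities with $\phi w$ gives
\[
\int\phi|\nabla w|^p\dd x\le C\int w|\nabla\phi|\,(|\nabla v|+\lambda|\nabla u|)^{p-1}\dd x.
\]
The gradients on the right are not controlled by $\nabla w$. However, $\lambda u<w/\eps$ on the smaller set $\{v>(1+\eps)\lambda u\}$. On that set, Hardy's inequality $\int f^p|\nabla\log u|^p\dd x\le C\int|\nabla f|^p\dd x$ with $f=\phi w$ bounds the energy of $\lambda u$ by that of $\phi w$. Alternating the two estimates along infinitely many levels gives a Caccioppoli inequality for $w$, at the price of a small change of $\lambda$. De Giorgi's iteration changes the level at every step anyway, so it can pay this price. Two ideas from the linear theory lie behind this argument. The quotient is estimated directly, as in the Doob transform method of \cite{GS}. The iteration exploits the thinness of the set where $u$ is small, as in the box argument of \cite{BaBu,Aik}.

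In Lipschitz domains, Lewis and Nystr\"om~\cite{LN2} also proved that $v/u$ is H\"older continuous up to the boundary. We do not obtain this, and it is false under our hypotheses; see Subsection~\ref{subsec:counter}.

Section~\ref{sec:results} states the framework and the results. Section~\ref{sec:basic} collects elementary facts on energy measures. The Caccioppoli inequality is proved in Section~\ref{sec:cacc}, the estimate \eqref{eq:intro} in Section~\ref{sec:quot}, and the boundary Harnack principle in Section~\ref{sec:bhp}. Section~\ref{sec:ex} contains examples and Section~\ref{sec:open} lists open problems. The only result quoted in Sections~\ref{sec:basic}--\ref{sec:bhp}, beyond basic measure theory, is the John--Nirenberg inequality.

\subsection*{Notation}
\begin{itemize}
\item We fix $p\in(1,\infty)$ and set $p'=p/(p-1)$. The symbols $\vee$ and $\wedge$ denote maximum and minimum, and $f^+=f\vee0$.
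\item Balls $B=B(x,r)$ are open and come with a center and a radius. We write $\lambda B=B(x,\lambda r)$, and $f_B$ is the $m$-average of $f$ over $B$.
\item For an open set $\Omega\subset X$, $\delta_\Omega(x)=d(x,X\setminus\Omega)$. Curves are parametrized by arc length.
\item A function $v$ on an open set $U$ \emph{vanishes on} $E\subset\partial U$ if $v(x)\to0$ as $U\ni x\to\zeta$, for every $\zeta\in E$.
\end{itemize}

\section{Framework and main results}\label{sec:results}

Let $(X,d)$ be a metric space whose bounded closed subsets are compact, and let $m$ be a Radon measure on $X$ with full support. The following notion covers both $p$-energy forms and quasilinear equations that are not variational. The model is $\G f=|\nabla f|^p\dd x$ and $\G{f;g}=|\nabla f|^{p-2}\nabla f\cdot\nabla g\dd x$.

\begin{defi}\label{defi:structure}
A \emph{strongly local $p$-structure} consists of a linear space $\Cc\subset C_c(X)$, finite Borel measures $\G f$ and finite signed Borel measures $\G{f;g}$, for $f,g\in\Cc$. We require that, for some $\Lambda,s\ge1$, the following hold for all $f,g,h\in\Cc$ and all Borel sets $E$.
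\begin{description}
\item[(G1)] (Regularity) $\Cc$ is dense in $(C_c(X),\|\cdot\|_\infty)$, and $\varphi\circ f\in\Cc$ for every locally Lipschitz $\varphi:\R\to\R$ with $\varphi(0)=0$.
\item[(G2)] The map $f\mapsto\G f(E)^{1/p}$ is a seminorm.
\item[(G3)] (Locality) If $f-h$ is constant on $E$, then $\G f(E)=\G h(E)$ and $\G{f;g}(E)=\G{h;g}(E)$.
\item[(G4)] (Chain rule) $\G{f;g}$ is linear in $g$, and $\G{tf;g}=t^{p-1}\G{f;g}$ for $t>0$. If $\varphi\in C^1(\R)$ and $\varphi(0)=0$, then $\G{f;\varphi\circ g}=\varphi'(g)\dd\G{f;g}$.
\item[(G5)] (Boundedness) $|\G{f;g}(E)|\le\Lambda\,\G f(E)^{1/p'}\,\G g(E)^{1/p}$.
\item[(G6)] (Monotonicity) The measure $\M{f,g}=\G{f;f-g}-\G{g;f-g}$ is nonnegative, and
\[
\G{f-g}(E)\le\Lambda\,\M{f,g}(E)^{1/s}\bigl(\G f(E)+\G g(E)\bigr)^{1-1/s}.
\]
\end{description}
\end{defi}

By (G1), $\Cc$ is an algebra and a lattice. If $K$ is a compact subset of an open set $U$, truncating a uniform approximation of a bump function gives $\chi\in\Cc$ with $\one_K\le\chi\le1$ and $\operatorname{supp}\chi\subset U$.

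Let $\Cl(U)$ be the space of functions on $U$ that agree on each compact subset of $U$ with an element of $\Cc$. It is an algebra containing the constants. It contains $\varphi\circ f$ whenever it contains $f$ and $\varphi$ is locally Lipschitz on an open interval containing $f(U)$. Its compactly supported elements, extended by zero, belong to $\Cc$. By (G3)--(G5), $\G{f;g}$ is also local in $g$. Hence $\G f$ and $\G{f;g}$ are well defined for $f,g\in\Cl(U)$, and (G2)--(G6) hold for them on compact subsets of $U$.

\begin{defi}
A function $u\in\Cl(U)$ is \emph{superharmonic} on $U$ if $\G{u;\psi}(U)\ge0$ for every nonnegative $\psi\in\Cc$ with support in $U$. It is \emph{subharmonic} if the reverse inequality holds, and \emph{harmonic} if both hold.
\end{defi}

These classes are preserved by adding a constant and by multiplying by a positive constant.

\begin{asm}\label{asm:main}
A strongly local $p$-structure is given. There are $C_0\ge1$, $\sigma\ge2$, $0<\beta_1\le\beta_2$ and $\Psi:(0,\infty)\to(0,\infty)$ with
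\[
C_0^{-1}(R/r)^{\beta_1}\le\Psi(R)/\Psi(r)\le C_0(R/r)^{\beta_2}\qquad(0<r\le R)
\]
such that the following hold for every ball $B=B(x,r)$ and every $f\in\Cc$.
\begin{description}
\item[(VD)] $m(2B)\le C_0\,m(B)$.
\item[(PI)] $\int_B|f-f_B|^p\dd m\le C_0\Psi(r)\,\G f(\sigma B)$.
\item[(Gcap)] There is $\phi\in\Cc$ with $\one_B\le\phi\le\one_{\sigma B}$ and
\[
\int_X|f|^p\dd\G\phi\le C_0\,\G f(\sigma B)+\frac{C_0}{\Psi(r)}\int_{\sigma B}|f|^p\dd m.
\]
\end{description}
\end{asm}

In (Gcap) the function $\phi$ may depend on $f$, as in the generalized capacity condition of \cite{GHL}. Thus (Gcap) is a weak form of the cutoff Sobolev inequality. In $\R^n$ it holds with $\Psi(r)=r^p$ and a Lipschitz cutoff. We call $p,\Lambda,s,C_0,\sigma,\beta_1,\beta_2$ the \emph{data}.

Our first result makes no assumption on the open set.

\begin{thm}\label{thm:main1}
Suppose that Assumption~\ref{asm:main} holds, and let $\gamma\in(0,1]$. Let $B$ be a ball and let $U\subset4B$ be an open set that meets $B$. Write $\|h\|_q=(m(B)^{-1}\int_U|h|^q\dd m)^{1/q}$. Let $u>0$ be superharmonic on $U$ with $\|1/u\|_\gamma<\infty$. Let $v\ge0$ be subharmonic on $U$ and vanish on $\partial U\cap4B$. Then the following hold, with positive constants depending only on the data and $\gamma$.
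\begin{enumerate}
\item $\sup_{U\cap B}v/u\le C\,\|v\|_\gamma\,\|1/u\|_\gamma$.
\item If $\eps\in(0,1]$ and $\|(v-u)^+\|_p\,\|1/u\|_\gamma\le c\,\eps^{\kappa}$, then $v\le(1+\eps)u$ on $U\cap B$.
\end{enumerate}
\end{thm}

\begin{defi}
Let $\Omega\subset X$ be open and $A\ge1$.
\begin{enumerate}
\item $\Omega$ is an \emph{$A$-uniform domain} if any $x,y\in\Omega$ are joined by a curve $\omega:[0,\ell]\to\Omega$ with $\ell\le A\,d(x,y)$ and $\delta_\Omega(\omega(t))\ge(t\wedge(\ell-t))/A$ for all $t$.
\item A set $U\subset\Omega$ is \emph{$(A,r)$-accessible from $x_0$ in $\Omega$} if $\delta_\Omega(x_0)\ge r/A$ and, for each $x\in U$, there is a curve $\omega:[0,\ell]\to\Omega$ from $x$ to $x_0$ with $\ell\le Ar$ and $\delta_\Omega(\omega(t))\ge t/A$ for all $t$.
\end{enumerate}
\end{defi}

The second notion is a local John condition. Bounded Lipschitz domains and NTA domains in $\R^n$ are uniform.

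\begin{thm}[Boundary Harnack principle]\label{thm:main2}
Suppose that Assumption~\ref{asm:main} holds. Let $\Omega\subset X$ be open, $B=B(\xi,r)$ and $A\ge1$. The following hold with $C$ depending only on the data and $A$.
\begin{enumerate}
\item Let $U\subset\Omega\cap4B$ be open and $(A,r)$-accessible from $x_0$ in $\Omega$. If $u,v$ are positive and harmonic on $\Omega$ and $v|_U$ vanishes on $\partial U\cap4B$, then $v/u\le C\,v(x_0)/u(x_0)$ on $U\cap B$.
\item Let $\Omega$ be $A$-uniform, $\xi\in\partial\Omega$ and $r<\operatorname{diam}\Omega$. If $u,v$ are positive and harmonic on $\Omega\cap15AB$ and vanish on $\partial\Omega\cap15AB$, then
\[
\frac{v(x)}{u(x)}\le C\,\frac{v(y)}{u(y)}\qquad\text{for all }x,y\in\Omega\cap B.
\]
\item In the situation of {\rm(2)}, there is a unique Radon measure $\mu_u$ on $B$ with $\int\phi\dd\mu_u=-\G{u;\phi}(\Omega\cap B)$ for all $\phi\in\Cc$ supported in $B$, and likewise for $v$. For every $x\in\Omega\cap B$,
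\[
C^{-1}u(x)^{1-p}\mu_u\le v(x)^{1-p}\mu_v\le C\,u(x)^{1-p}\mu_u.
\]
\end{enumerate}
\end{thm}

The measure $\mu_u$ is carried by $\partial\Omega$ and is called the $p$-harmonic measure associated with $u$. We state the Euclidean case separately.

\begin{cor}\label{cor:euclid}
Let $q\ge p$ and $\Lambda\ge1$. Let $\Aa:\R^n\times\R^n\to\R^n$ be measurable in the first variable and continuous in the second, with
\begin{equation}\label{eq:A}
\begin{gathered}
\Aa(x,t\zeta)=t^{p-1}\Aa(x,\zeta)\quad(t>0),\qquad|\Aa(x,\zeta)|\le\Lambda|\zeta|^{p-1},\\
(\Aa(x,\zeta)-\Aa(x,\zeta'))\cdot(\zeta-\zeta')\ge\Lambda^{-1}|\zeta-\zeta'|^q(|\zeta|+|\zeta'|)^{p-q}\quad(\zeta\ne\zeta').
\end{gathered}
\end{equation}
Then Theorem~\ref{thm:main2} holds for continuous weak solutions of $\operatorname{div}\Aa(x,\nabla u)=0$, with $C=C(n,p,q,\Lambda,A)$. In particular, the boundary Harnack principle holds for the $p$-Laplacian in every uniform domain of $\R^n$.
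\end{cor}

\section{Basic properties of energy measures}\label{sec:basic}

Assumption~\ref{asm:main} is in force in Sections~\ref{sec:basic}--\ref{sec:bhp}. The constants $c,C$ may change from line to line. They depend only on the data, and on $\gamma$ and $A$ when these are present. We use two standard consequences of (VD). First, there is $Q\ge1$ such that
\begin{equation}\label{eq:vd}
m(B(y,\rho))\ge c\,(\rho/r)^Q\,m(B(x,r))\qquad(\rho\le r,\ d(x,y)\le4r).
\end{equation}
Second, if $\{x_i\}$ is $\delta$-separated, then the balls $B(x_i,\sigma\delta)$ have overlap at most $C$.

\begin{lem}\label{lem:calc}
Let $f,g,h\in\Cl(U)$.
\begin{enumerate}
\item $\G f\le\Lambda^s\,\G{f;f}$ and $\G{h;fg}=f\dd\G{h;g}+g\dd\G{h;f}$.
\item For nonnegative Borel functions $k_1,k_2$,
\[
\int k_1k_2\dd|\G{f;g}|\le\Lambda\left(\int k_1^{p'}\dd\G f\right)^{1/p'}\left(\int k_2^p\dd\G g\right)^{1/p}.
\]
\item $\G{fg}\le C(|f|^p\dd\G g+|g|^p\dd\G f)$. If $\varphi$ is $C^1$ on an open interval containing $f(U)$, then $\G{\varphi\circ f}\le C|\varphi'(f)|^p\dd\G f$.
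\end{enumerate}
\end{lem}

\begin{proof}
The first part of (1) is (G6) with $g=0$. The second follows from (G4) with $\varphi(t)=t^2$ by polarization. For simple $k_1,k_2$, (2) follows from a Hahn decomposition, (G5) and H\"older's inequality for sums. The general case follows by monotone convergence. For a Borel set $E$ relatively compact in $U$, (1) and (2) give
\[
\G{fg}(E)\le\Lambda^{s+1}\G{fg}(E)^{1/p'}\left[\Bigl(\int_E|f|^p\dd\G g\Bigr)^{1/p}+\Bigl(\int_E|g|^p\dd\G f\Bigr)^{1/p}\right].
\]
This proves the first part of (3). The second is proved in the same way from (G4).
\end{proof}

The next lemma is the classical logarithmic estimate; cf.~\cite[Chapter 3]{HKM}.

\begin{lem}[Hardy's inequality]\label{lem:hardy}
Let $u>0$ be superharmonic on $U$, and let $f\in\Cc$ be nonnegative with support in $U$. Then
\[
\int_U(f/u)^p\dd\G u\le C\,\G f(X).
\]
\end{lem}

\begin{proof}
Let $H<\infty$ be the left-hand side. Testing with $f^pu^{1-p}$ gives
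\[
(p-1)\int_U(f/u)^p\dd\G{u;u}\le p\int_U(f/u)^{p-1}\dd\G{u;f}.
\]
By Lemma~\ref{lem:calc}, $(p-1)\Lambda^{-s}H\le p\Lambda H^{1/p'}\G f(X)^{1/p}$.
\end{proof}

Averaging over thin shells makes the first constant in (Gcap) small. This device comes from \cite{AB}.

\begin{lem}\label{lem:cutoff}
Write $B_\rho=B(\xi,\rho)$. Let $\rho>0$, $0<t\le r$, $N\in\mathbb N$ and $f\in\Cc$. There is $\phi\in\Cc$ with $\one_{B_\rho}\le\phi\le\one_{B_{\rho+t}}$ and
\[
\int_X|f|^p\dd\G\phi\le\frac C{N^p}\left(\G f(B_{\rho+t})+\Bigl(\frac{Nr}t\Bigr)^{\beta_2}\frac1{\Psi(r)}\int_{B_{\rho+t}}|f|^p\dd m\right).
\]
\end{lem}

\begin{proof}
Set $\delta=t/(4\sigma N)$ and $\rho_j=\rho+2j\sigma\delta$, so that $\rho_N=\rho+t/2$. Let $\{x_i\}$ be a maximal $\delta$-separated subset of $B_{\rho_N}$. Let $\phi_i$ be given by (Gcap) for $f$ and $B(x_i,\delta)$. Define
\[
\chi_j=\max\{\phi_i\mid d(\xi,x_i)<\rho_{j-1}+\delta\},\qquad\phi=\frac1N\sum_{j=1}^N\chi_j.
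\]
Then $\one_{B_{\rho_{j-1}}}\le\chi_j\le\one_{B_{\rho_j}}$. Thus $\phi$ is constant on $B_{\rho_0}$ and on $X\setminus B_{\rho_N}$, and $\phi-\chi_j/N$ is constant on $B_{\rho_j}\setminus B_{\rho_{j-1}}$. At each point, $\chi_j$ equals one of the $\phi_i$. Hence (G2) and (G3) give $\G\phi\le N^{-p}\sum_i\G{\phi_i}$. The balls $B(x_i,\sigma\delta)$ lie in $B_{\rho+t}$ and have bounded overlap. We sum (Gcap) over $i$ and use $\Psi(r)/\Psi(\delta)\le C(Nr/t)^{\beta_2}$.
\end{proof}

\section{A Caccioppoli inequality with a change of level}\label{sec:cacc}

This section contains the key estimate. We work in the following situation.

\begin{asm}\label{asm:pair}
$U\subset X$ is open, $\xi\in X$, $r>0$ and $B_\rho=B(\xi,\rho)$. The function $u>0$ is superharmonic on $U$, and $v$ is subharmonic on $U$. The set $\{x\in U\cap B_{2r}\mid v(x)>0\}$ is contained in a compact set $K\subset U$.
\end{asm}

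Fix $\chi\in\Cc$ with $\one_K\le\chi\le1$ and $\operatorname{supp}\chi\subset U$. For $\lambda>0$, set
\[
w_\lambda=\chi\cdot(v-\lambda u)^+\in\Cc.
\]
Then $w_\lambda=(v-\lambda u)^+$ on $U\cap B_{2r}$, and $w_\lambda=0$ off $U$. For $\rho\le2r$, define
\[
S(\lambda,\rho)=\bigl(\G v+\G{\lambda u}\bigr)\bigl(\{w_\lambda>0\}\cap B_\rho\bigr).
\]
By (G2) and (G3),
\begin{equation}\label{eq:apriori}
2^{1-p}\,\G{w_\lambda}(B_\rho)\le S(\lambda,\rho)\le\G v(K)+\lambda^p\,\G u(K)<\infty.
\end{equation}
We put $a=ps\beta_2$ and $\theta=4^{-a}/2$.

\begin{lem}\label{lem:onestep}
Let $\lambda>0$, $\eps\in(0,1]$ and $r\le\rho<\rho+t\le2r$. Then
\[
S((1+\eps)\lambda,\rho)\le\theta\,S(\lambda,\rho+t)+C\Bigl(\frac r{\eps t}\Bigr)^a\frac1{\Psi(r)}\int_{B_{\rho+t}}w_\lambda^p\dd m.
\]
\end{lem}

\begin{proof}
Write $w=w_\lambda$ and $S=S(\lambda,\rho+t)$. For $N\in\mathbb N$ to be chosen, set
\[
T=S+\Bigl(\frac{Nr}t\Bigr)^{\beta_2}\frac1{\Psi(r)}\int_{B_{\rho+t}}w^p\dd m.
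\]
By Lemma~\ref{lem:cutoff} and \eqref{eq:apriori}, there are $\phi_1,\phi_2\in\Cc$ with
\begin{equation}\label{eq:phis}
\one_{B_\rho}\le\phi_1\le\one_{B_{\rho+t/2}}\le\phi_2\le\one_{B_{\rho+t}},\qquad\int_Xw^p\dd\G{\phi_i}\le CN^{-p}T.
\end{equation}

We first bound the energy of $w$. The function $\phi_2w$ is nonnegative and supported in $U$, so $\G{v;\phi_2w}(U)\le0\le\G{\lambda u;\phi_2w}(U)$. We expand both sides by Lemma~\ref{lem:calc}~(1). By locality, only the set $\{w>0\}\cap B_{\rho+t}$ contributes, and there $w=v-\lambda u$. Therefore
\begin{align*}
\int_{\{w>0\}}\phi_2\dd\M{v,\lambda u}&\le\int_{\{w>0\}\cap B_{\rho+t}}w\dd\bigl(\G{\lambda u;\phi_2}-\G{v;\phi_2}\bigr)\\
&\le2\Lambda S^{1/p'}\Bigl(\int_Xw^p\dd\G{\phi_2}\Bigr)^{1/p}\le\frac{CT}N
\end{align*}
by Lemma~\ref{lem:calc}~(2) and \eqref{eq:phis}. Now (G6), applied on $\{w>0\}\cap B_{\rho+t/2}$, gives
\[
\G w(B_{\rho+t/2})\le\Lambda\,(CT/N)^{1/s}S^{1-1/s}\le CN^{-1/s}T.
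\]
Let $f=\phi_1w$. By Lemma~\ref{lem:calc}~(3) and \eqref{eq:phis},
\begin{equation}\label{eq:energyf}
\G f(X)\le CN^{-1/s}T.
\end{equation}

We next bound the energies of $u$ and $v$ separately at the higher level. On $E=\{w_{(1+\eps)\lambda}>0\}\cap B_\rho$ we have $f=v-\lambda u>\eps\lambda u$. Hence Lemma~\ref{lem:hardy} gives
\[
\G{\lambda u}(E)\le\eps^{-p}\int_U(f/u)^p\dd\G u\le C\eps^{-p}\,\G f(X).
\]
Since $v=f+\lambda u$ on $E$, we also have $\G v(E)\le2^{p-1}(\G f(X)+\G{\lambda u}(E))$. Together with \eqref{eq:energyf}, this yields
\[
S((1+\eps)\lambda,\rho)\le C_1\eps^{-p}N^{-1/s}T
\]
for some $C_1\ge1$. Choose $N=\lceil(C_1\theta^{-1}\eps^{-p})^s\rceil$. Then the right-hand side is at most $\theta T$, and $(Nr/t)^{\beta_2}\le C(r/(\eps t))^a$.
\end{proof}

\begin{prop}\label{prop:cacc}
Under Assumption~\ref{asm:pair}, let $\lambda>0$, $\eps\in(0,1]$ and $r\le\rho<\rho+t\le2r$. Then
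\[
\G{w_{(1+\eps)\lambda}}(B_\rho)\le C\Bigl(\frac r{\eps t}\Bigr)^a\frac1{\Psi(r)}\int_{B_{\rho+t}}w_\lambda^p\dd m.
\]
\end{prop}

\begin{proof}
Let $I=(r/(\eps t))^a\Psi(r)^{-1}\int_{B_{\rho+t}}w_\lambda^p\dd m$. For $j\ge0$, set
\[
\lambda_j=(1+2^{-j}\eps)\lambda,\qquad\rho_j=\rho+(1-2^{-j})t,\qquad S_j=S(\lambda_j,\rho_j).
\]
Then $\lambda_j/\lambda_{j+1}-1\in[2^{-j-2}\eps,1]$, $\rho_{j+1}-\rho_j=2^{-j-1}t$ and $w_{\lambda_{j+1}}\le w_\lambda$. Lemma~\ref{lem:onestep} gives $S_j\le\theta S_{j+1}+C4^{aj}I$. Since $4^a\theta=1/2$, we obtain $S_0\le\theta^jS_j+2CI$ for every $j$. The sequence $\{S_j\}$ is bounded by \eqref{eq:apriori}, so $S_0\le2CI$. The first inequality in \eqref{eq:apriori} finishes the proof.
\end{proof}

\section{Local boundedness of quotients}\label{sec:quot}

We now run De Giorgi's iteration on the level sets of $v/u$.

\begin{prop}\label{prop:dg}
Let $\gamma\in(0,1]$. There are $c_*,a_*>0$, depending only on the data and $\gamma$, with the following property. If Assumption~\ref{asm:pair} holds, $\eps\in(0,1]$ and
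\[
\int_{U\cap B_{2r}}u^{-\gamma}\dd m\le m(B_r),\qquad\int_{B_{2r}}w_1^p\dd m\le c_*\eps^{a_*}m(B_r),
\]
then $v\le(1+\eps)u$ on $U\cap B_r$.
\end{prop}

\begin{proof}
For $k\ge0$, set $\lambda_k=1+(1-2^{-k})\eps$, $\rho_k=(1+2^{-k})r$, $f_k=w_{\lambda_k}$ and
\[
Y_k=\frac1{m(B_r)}\int_{B_{\rho_k}}f_k^p\dd m.
\]
The sequence $\{Y_k\}$ is nonincreasing. It suffices to prove that $Y_k\to0$, since then the continuous function $w_{1+\eps}$ vanishes on $B_r$. We may assume that $Y_k>0$ for all $k$.

On $E_k=\{f_{k+1}>0\}\cap B_{\rho_k}$ we have $f_k>2^{-k-1}\eps u$. Split $E_k$ according to whether $u<h$ or $u\ge h$, where $h=Y_k^{1/(p+\gamma)}$. Chebyshev's inequality gives
\[
\frac{m(E_k)}{m(B_r)}\le h^\gamma+\Bigl(\frac{2^{k+1}}{\eps h}\Bigr)^pY_k\le2\Bigl(\frac{2^{k+1}}\eps\Bigr)^pY_k^{\gamma/(p+\gamma)}=:\mu_k.
\]
Let $\delta=C_2\mu_k^{1/Q}r$ with $C_2=(2/c)^{1/Q}$, where $c$ is the constant in \eqref{eq:vd}. We claim that
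\begin{equation}\label{eq:rec}
Y_{k+1}\le C\,(4^k/\eps)^a\,(\delta/r)^{\beta_1}\,Y_k.
\end{equation}
Let $t=2^{-k-2}r$, so that $\rho_{k+1}+2t=\rho_k$. If $\sigma\delta>t$, then \eqref{eq:rec} follows from $Y_{k+1}\le Y_k$ and $a\ge\beta_1$.

Suppose that $\sigma\delta\le t$, and let $x\in B_{\rho_{k+1}}$. By \eqref{eq:vd}, $m(B(x,\delta))\ge2m(E_k)$. So $f_{k+1}$ vanishes on at least half of the measure of $B(x,\delta)$, and (PI) yields
\[
\int_{B(x,\delta)}f_{k+1}^p\dd m\le C\Psi(\delta)\,\G{f_{k+1}}(B(x,\sigma\delta)).
\]
Sum this over a maximal $\delta$-separated subset of $B_{\rho_{k+1}}$. Since $\lambda_{k+1}/\lambda_k-1\in[2^{-k-2}\eps,1]$, Proposition~\ref{prop:cacc} then gives
\[
\int_{B_{\rho_{k+1}}}f_{k+1}^p\dd m\le C\Psi(\delta)\,\G{f_{k+1}}(B_{\rho_{k+1}+t})\le C\,\frac{\Psi(\delta)}{\Psi(r)}\Bigl(\frac{4^k}\eps\Bigr)^a\int_{B_{\rho_k}}f_k^p\dd m.
\]
This proves \eqref{eq:rec}.

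Inserting the value of $\delta$, we obtain
\[
Y_{k+1}\le C_3\,(4^k/\eps)^b\,Y_k^{1+\nu},\qquad b=a+\frac{p\beta_1}Q,\qquad\nu=\frac{\gamma\beta_1}{Q(p+\gamma)}.
\]
If $C_3\eps^{-b}Y_0^\nu\le4^{-b/\nu}$, then $Y_k\le4^{-kb/\nu}Y_0$ by induction. This condition holds when $a_*=b/\nu$ and $c_*$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Write $B=B(\xi,r)$, and extend $v$ by zero to a continuous function on $4B$. For $\tau>0$, the set $\{v\ge\tau\}\cap\{d(\xi,\cdot)\le3r\}$ is a compact subset of $U$. Hence the subharmonic function $v-\tau$ and any positive superharmonic function on $U$ satisfy Assumption~\ref{asm:pair}, for any ball $B'$ with $2B'\subset3B$ in the role of $B_r$. Letting $\tau\downarrow0$, we see that Proposition~\ref{prop:dg} applies to $v$ itself on such balls, with $(v-u)^+$ on $U$ in the role of $w_1$.

Multiplying both $u$ and $v$ by $\|1/u\|_\gamma$ and taking $B'=B$, we obtain (2).

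For (1), let $\tilde u>0$ be superharmonic on $U$ with $\|1/\tilde u\|_\gamma<\infty$. Normalize $\tilde u$ and $v$ separately, take $\eps=1$, and use $(v-\tilde u)^+\le v$. This gives, whenever $2B'\subset3B$,
\begin{equation}\label{eq:Lp}
\sup_{U\cap B'}\frac v{\tilde u}\le C\left(\frac1{m(B')}\int_{2B'}v^p\dd m\right)^{1/p}\left(\frac1{m(B')}\int_{U\cap2B'}\tilde u^{-\gamma}\dd m\right)^{1/\gamma}.
\end{equation}
By the case $B'=B$ and $\tilde u=u$, it remains to show that $\sup_{2B}v\le C\|v\|_\gamma$.

Let $H=\sup_{x\in3B}(3r-d(\xi,x))^{Q/\gamma}v(x)$, which is finite. Fix $x\in3B$ and let $\rho=(3r-d(\xi,x))/4$. Then $v\le H\rho^{-Q/\gamma}$ on $B(x,2\rho)$. By \eqref{eq:Lp} with $\tilde u=1$ and $B'=B(x,\rho)$, and by \eqref{eq:vd},
\[
v(x)^p\le C\,(r/\rho)^Q\bigl(H\rho^{-Q/\gamma}\bigr)^{p-\gamma}\|v\|_\gamma^\gamma.
\]
Multiply by $\rho^{Qp/\gamma}$ and take the supremum over $x$. We get $H^p\le Cr^QH^{p-\gamma}\|v\|_\gamma^\gamma$. Hence $\sup_{2B}v\le r^{-Q/\gamma}H\le C\|v\|_\gamma$.
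\end{proof}

\section{Proof of the boundary Harnack principle}\label{sec:bhp}

We need the interior Harnack inequality. It is known in the main examples (see \cite{HKM,Yan}), and we include the short deduction from Theorem~\ref{thm:main1} by Moser's argument. We use the John--Nirenberg inequality for doubling measures \cite[Theorem 3.20]{BjBj} in the following form. Let $B_0$ be a ball of radius $r_0$. Suppose that $\int_{B'}|f-f_{B'}|\dd m\le L\,m(B')$ for all balls $B'$ with center in $5B_0$ and radius at most $10r_0$. Then $\int_{B_0}\exp(c|f-f_{B_0}|/L)\dd m\le C\,m(B_0)$.

\begin{lem}\label{lem:ehi}
Let $\sigma_1=50\sigma^2$. If $B$ is a ball and $h>0$ is harmonic on $\sigma_1B$, then $\sup_Bh\le C\inf_Bh$.
\end{lem}

\begin{proof}
Let $r$ be the radius of $B$. Let $B'$ have center in $20B$ and radius $\rho\le40r$. Apply (Gcap) to the ball $\sigma B'$ and a function equal to $1$ on $\sigma^2B'$. We obtain $\phi\in\Cc$ with $\one_{\sigma B'}\le\phi\le\one_{\sigma^2B'}$ and $\G\phi(X)\le C\,m(B')/\Psi(\rho)$. By Lemmas~\ref{lem:calc}~(3) and~\ref{lem:hardy},
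\[
\G{\log h}(\sigma B')\le C\int(\phi/h)^p\dd\G h\le C\,m(B')/\Psi(\rho).
\]
By (PI), the mean oscillation of $\log h$ on $B'$ is at most $C$. Take $U=4B$ in the notation of Theorem~\ref{thm:main1}. The John--Nirenberg inequality gives $\|h\|_\gamma\|1/h\|_\gamma\le C$ for some $\gamma\in(0,1]$ depending only on the data. Theorem~\ref{thm:main1}~(1), applied to $(v,u)=(h,1)$ and to $(v,u)=(1,h)$, gives $\sup_Bh\le C\|h\|_\gamma$ and $\sup_B(1/h)\le C\|1/h\|_\gamma$.
\end{proof}

The next lemma is the usual combination of Harnack chains and porosity of the boundary.

\begin{lem}\label{lem:integrable}
Let $B=B(\xi,r)$, and let $U\subset\Omega\cap4B$ be open and $(A,r)$-accessible from $x_0$ in $\Omega$. There is $\gamma\in(0,1]$, depending only on the data and $A$, such that every positive harmonic function $h$ on $\Omega$ satisfies
\[
\int_U\bigl(h/h(x_0)\bigr)^{\pm\gamma}\dd m\le C\,m(B).
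\]
\end{lem}

\begin{proof}
Let $\delta=\delta_\Omega\wedge r$, which is $1$-Lipschitz. Fix $x\in U$, and let $\omega:[0,\ell]\to\Omega$ be a curve from $x$ to $x_0$ as in the definition of accessibility. Then
\[
\delta(\omega(t))\ge(\delta(x)-t)\vee\frac tA\ge\frac{\delta(x)+t}{2A+1}.
\]
By Lemma~\ref{lem:ehi}, $h(\omega(t))$ changes by a factor at most $C$ while $\delta(x)+t$ is multiplied by $1+(2\sigma_1(2A+1))^{-1}$. Since $\ell\le Ar$, we reach $x_0$ in at most $C(1+\log(r/\delta(x)))$ such steps. Hence, for some $b>0$,
\begin{equation}\label{eq:chain}
\bigl(h(x)/h(x_0)\bigr)^{\pm1}\le C\,(r/\delta(x))^b\qquad(x\in U).
\end{equation}

Next let $0<\tau\le r/(4A^2)$, $F=\{x\in U\mid\delta(x)<\tau\}$ and $F_\rho=\{z\in X\mid d(z,F)<\rho\}$. Suppose that $4A\tau\le\rho\le r/A$. The curve from a point $x\in F$ to $x_0$ has length at least $r/A-\tau\ge\rho/2$. Its point $y=\omega(\rho/2)$ satisfies $d(y,F)\ge\rho/(2A)-\tau\ge\rho/(4A)$. Thus
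\[
B(y,\rho/(8A))\subset B(x,\rho)\setminus F_{\rho/(8A)}.
\]
Let $x$ run through a maximal $2\rho$-separated subset of $F$. The balls $B(x,\rho)$ are disjoint subsets of $F_\rho$, and the balls $B(x,3\rho)$ cover $F_\rho$. By (VD), $m(F_\rho)\le C\,m(F_\rho\setminus F_{\rho/(8A)})$, that is,
\[
m(F_{\rho/(8A)})\le(1-C^{-1})\,m(F_\rho).
\]
We iterate this from $\rho=r/A$, where $F_\rho\subset5B$. For some $\eta>0$ we obtain
\[
m(\{x\in U\mid\delta(x)<\tau\})\le C\,(\tau/r)^\eta\,m(B).
\]
Together with \eqref{eq:chain}, this proves the lemma with $\gamma=1\wedge(\eta/(2b))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
(1) Lemma~\ref{lem:integrable} gives $\|v\|_\gamma\le Cv(x_0)$ and $\|1/u\|_\gamma\le C/u(x_0)$. Now apply Theorem~\ref{thm:main1}~(1).

(2) Choose $z,z'\in\Omega$ with $d(z,\xi)<r/4$ and $d(z',\xi)>r/2$. Let $x_0$ be the point with parameter $r/8$ on a uniform curve from $z$ to $z'$. Then $x_0\in B$ and $\delta_\Omega(x_0)\ge r/(8A)$.

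For $x\in\Omega\cap4B$, let $\omega:[0,\ell]\to\Omega$ be a uniform curve from $x$ to $x_0$. Then $\ell\le5Ar$, and $\omega$ stays in $9AB$. For $t\le\ell/2$ we have $\delta_\Omega(\omega(t))\ge t/A$. For $t\ge\ell/2$ we have
\[
\delta_\Omega(\omega(t))\ge\Bigl(\frac r{8A}-(\ell-t)\Bigr)\vee\frac{\ell-t}A\ge\frac r{8A(A+1)}\ge\frac t{80A^3}.
\]
Thus $U=\Omega\cap4B$ is $(80A^3,r)$-accessible from $x_0$ in $\Omega\cap15AB$. Since $\partial U\cap4B\subset\partial\Omega$, we can apply (1) to $(u,v)$ and to $(v,u)$. This proves (2).

(3) For $\tau>0$, apply Proposition~\ref{prop:cacc} to the subharmonic function $u-\tau$ and the constant superharmonic function $\tau$, with $\lambda=\eps=1$ and $\rho=t=r$. We obtain
\[
\G u(\{u>3\tau\}\cap B)\le C\,\Psi(r)^{-1}\int_{\Omega\cap2B}u^p\dd m.
\]
Hence $\G u(\Omega\cap B)<\infty$. Therefore $L_u(\phi)=-\G{u;\phi}(\Omega\cap B)$ is defined for all $\phi\in\Cc$ supported in $B$, and so is $L_v(\phi)$.

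Let $\lambda=2\sup_{\Omega\cap B}v/u$ and $h=\lambda u-v$. Then $h>0$ on $\Omega\cap B$, and $h$ vanishes on $\partial\Omega\cap B$. Take nondecreasing $\eta_j\in C^1(\R)$ with $\eta_j=0$ on $(-\infty,1/j]$ and $\eta_j=1$ on $[2/j,\infty)$. For $\phi\ge0$, the function $\phi\,\eta_j(h)$ has compact support in $\Omega\cap B$. Using it to test $\lambda u$ and $v$ gives
\[
\int_{\Omega\cap B}\eta_j(h)\dd\bigl(\G{\lambda u;\phi}-\G{v;\phi}\bigr)=-\int_{\Omega\cap B}\phi\,\eta_j'(h)\dd\M{\lambda u,v}\le0.
\]
Letting $j\to\infty$, we get $L_v(\phi)\le\lambda^{p-1}L_u(\phi)$. The same computation with $(u,0)$ in place of $(\lambda u,v)$ gives $L_u(\phi)\ge0$, and likewise $L_v(\phi)\ge0$.

By (G1) and truncation, each nonnegative $g\in C_c(B)$ is a uniform limit of nonnegative elements of $\Cc$ supported in $\operatorname{supp}g$. The Riesz representation theorem therefore gives unique measures $\mu_u$ and $\mu_v$, and $\mu_v\le\lambda^{p-1}\mu_u$. By (2), $\lambda\le Cv(x)/u(x)$ for every $x\in\Omega\cap B$. Exchanging $u$ and $v$ finishes the proof.
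\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Quasilinear equations}

\begin{proof}[Proof of Corollary~\ref{cor:euclid}]
Let $m$ be Lebesgue measure, $\Cc=W^{1,p}(\R^n)\cap C_c(\R^n)$ and
\[
\G f=|\nabla f|^p\dd m,\qquad\G{f;g}=\Aa(x,\nabla f)\cdot\nabla g\dd m.
\]
Conditions (G1)--(G5) follow from \eqref{eq:A} and the standard rules for weak gradients. Let $k\ge0$ be the density of $\M{f,g}$. By \eqref{eq:A},
\[
|\nabla(f-g)|^p\le(\Lambda k)^{p/q}\bigl(|\nabla f|+|\nabla g|\bigr)^{p(1-p/q)}.
\]
H\"older's inequality gives (G6) with $s=q/p$ and a larger constant. Assumption~\ref{asm:main} holds with $\Psi(r)=r^p$. The $p$-Laplacian satisfies \eqref{eq:A} with $q=p\vee2$.
\end{proof}

The same verification works when $m$ is given by a $p$-admissible weight in the sense of \cite{HKM}. It also works for the horizontal gradient on a Carnot group, and for a Cheeger differential on a complete doubling space that supports a $p$-Poincar\'e inequality (see \cite{BjBj}).

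\subsection{$p$-energy forms}

Condition (G6) follows from Clarkson-type inequalities.

\begin{lem}\label{lem:clarkson}
Let $s\ge1$, and let $N$ be a nonnegative, convex, G\^ateaux differentiable function on a vector space. Suppose that
\begin{equation}\label{eq:clarkson}
N\Bigl(\frac{f+g}2\Bigr)^s+N\Bigl(\frac{f-g}2\Bigr)^s\le\Bigl(\frac{N(f)+N(g)}2\Bigr)^s.
\end{equation}
Then
\[
N\Bigl(\frac{f-g}2\Bigr)^s\le\frac s4\Bigl(\frac{N(f)+N(g)}2\Bigr)^{s-1}\bigl(DN(f)-DN(g)\bigr)[f-g].
\]
\end{lem}

\begin{proof}
Let $h=(f+g)/2$, $k=(f-g)/2$ and $\bar N=(N(f)+N(g))/2$. Then $N(k)^s\le\bar N^s-N(h)^s\le s\bar N^{s-1}(\bar N-N(h))$. By convexity, $N(h)\ge N(f)-DN(f)[k]$ and $N(h)\ge N(g)+DN(g)[k]$. Averaging these two inequalities bounds $\bar N-N(h)$ as required.
\end{proof}

Let $\mathcal E$ be a $p$-energy form with domain $\mathcal F\subset L^p(m)$ which satisfies the hypotheses of \cite[Theorem 2.6]{Sas2} with the core $\Cc=\mathcal F\cap C_c(X)$. Assume also that $\mathcal E$ is strongly local and satisfies the $p$-Clarkson inequalities. Let $\G f$ be its canonical energy measures, and set
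\[
\G{f;g}(E)=\frac1p\,\frac{\mathrm d}{\mathrm dt}\G{f+tg}(E)\Big|_{t=0}.
\]
We use the following results of Sasaya.
\begin{itemize}
\item The core satisfies (G1), and the measures $\G f$ satisfy (G2) and the first half of (G3) \cite[Theorem 2.6 and Lemma 6.8]{Sas2}.
\item The derivative $\G{f;g}$ exists, is a finite signed measure, is linear in $g$, and satisfies the chain rule in $g$ \cite[Lemma 7.11 and Theorem 7.12~(2)]{Sas2}.
\item For each Borel set $E$, the function $N=\G\cdot(E)$ satisfies \eqref{eq:clarkson} with $s=1\vee(p-1)^{-1}$; see \cite[Theorem 2.4]{Sas1} and \cite[Remark 8.8~(1)]{Sas2}.
\end{itemize}
The remaining parts of (G3)--(G5) follow by differentiating locality, homogeneity and the triangle inequality. Convexity and Lemma~\ref{lem:clarkson} give (G6). Thus $\mathcal E$ defines a strongly local $p$-structure.

For such forms, the cutoff in (Gcap) need not be assumed continuous. Suppose that the inequality holds for the ball $2B$ with some $\phi\in\mathcal F$. Choose $\chi_1,\chi_2\in\Cc$ with $\one_B\le\chi_1\le\phi\le\chi_2\le\one_{4\sigma B}$ almost everywhere, and $\phi_n\in\Cc$ converging to $\phi$ in $\mathcal F$. The functions $(\phi_n\vee\chi_1)\wedge\chi_2$ are bounded in the reflexive space $\mathcal F$ and converge to $\phi$ in $L^p(m)$. By Mazur's lemma, suitable convex combinations converge to $\phi$ in $\mathcal F$. Since $f$ is bounded, one of them satisfies (Gcap) with larger constants.

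Eriksson-Bique~\cite{EB} proved that (VD), (PI) and the capacity bound $\operatorname{cap}(B,X\setminus2B)\le Cm(B)/\Psi(r)$ imply the cutoff Sobolev inequality for such forms, and hence (Gcap). The $p$-energy forms of Murugan and Shimizu on the standard Sierpi\'nski carpet satisfy these three conditions \cite[Theorem 1.5]{MS}. Therefore Theorems~\ref{thm:main1} and~\ref{thm:main2} hold on the carpet for every $p\in(1,\infty)$. The Poincar\'e inequality and the capacity bound on all generalized Sierpi\'nski carpets are proved in \cite[Theorem 4.9]{Mur}.

\subsection{A quotient without a boundary limit}\label{subsec:counter}

\begin{prop}\label{prop:counter}
There is a strongly local $2$-structure on $\R^2$ satisfying Assumption~\ref{asm:main} with the following property. On a half-plane $\Omega$ there are positive harmonic functions $u\le v$, vanishing on $\partial\Omega$, such that $v/u$ has no limit at $0\in\partial\Omega$. Moreover, $u=v$ on a nonempty open set.
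\end{prop}

\begin{proof}
Let $m=|x|\dd x$; this weight is $2$-admissible \cite[Chapter 1]{HKM}. We use polar coordinates $(r,\vartheta)$ and write vectors $\zeta=(\zeta_1,\zeta_2)$ in the frame $(e_r,e_\vartheta)$. Let $\Omega=\{|\vartheta|<\pi/2\}$. For $\vartheta_1\in(0,\pi/2)$, set
\[
\Aa(x,\zeta)=\frac{(\zeta_1^3,\zeta_2^3)}{\sqrt{\zeta_1^4+\zeta_2^4}}+2\vartheta\,(\zeta_2,-\zeta_1)\quad\text{if }|\vartheta|<\vartheta_1,
\]
and $\Aa(x,\zeta)=\zeta$ otherwise. The second term is skew, and the first is half the gradient of $N(\zeta)=\|\zeta\|_{\ell^4}^2$. Clarkson's inequality~\cite{Cla} in $\ell^4$ states that $\|\zeta+\zeta'\|^4+\|\zeta-\zeta'\|^4\le2(\|\zeta\|^{4/3}+\|\zeta'\|^{4/3})^3$. By the power mean inequality, it implies \eqref{eq:clarkson} with $s=2$. By Lemma~\ref{lem:clarkson}, \eqref{eq:A} holds with $p=2$ and $q=4$.

A Lipschitz function $r\,k(\vartheta)$ has gradient $(k,k')$. Write $(A_1,A_2)=\Aa(x,(k,k'))$, which depends only on $\vartheta$. The function is harmonic if $A_2$ is absolutely continuous and
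\begin{equation}\label{eq:ode}
A_2'+2A_1=0.
\end{equation}
Let $k_0=1$ for $|\vartheta|\le\vartheta_1$. For $t=|\vartheta|-\vartheta_1\ge0$, let $k_0=\cos(\sqrt2\,t)-\sqrt2\,\vartheta_1\sin(\sqrt2\,t)$. Then $k_0$ solves \eqref{eq:ode}. Its first positive zero depends continuously on $\vartheta_1$, exceeds $\vartheta_1$, and tends to $\pi/(2\sqrt2)$ as $\vartheta_1\downarrow0$. So we can fix $\vartheta_1$ such that this zero is $\pi/2$. Let $u=r\,k_0(\vartheta)$.

We look for $v=u\exp(\int_{-\pi/2}^\vartheta z)$, where $z\ge0$ is continuous with compact support in $(-\vartheta_1,\vartheta_1)$. Set $\Phi(z)=z^3/\sqrt{1+z^4}$. Then \eqref{eq:ode} becomes
\begin{equation}\label{eq:riccati}
(\Phi\circ z)'=-2\vartheta z+R(z),\qquad R(z)=2-\frac{2+z^4}{\sqrt{1+z^4}}=O(z^8).
\end{equation}
Where $z>0$, the substitution $y=z^2$ turns this into
\[
\frac{3+y^2}{(1+y^2)^{3/2}}\,y'=-4\vartheta+\tilde R(y),\qquad\tilde R(y)=\frac{2R(\sqrt y)}{\sqrt y}.
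\]
Extend $\tilde R$ by zero for $y\le0$, so that it is $C^1$ on $\R$. The solution with $y(0)=0$ is negative for small $\vartheta\ne0$. By continuous dependence, the solution with $y(0)>0$ small is positive on an open interval $I\ni0$ and vanishes at its endpoints, with $\bar I\subset(-\vartheta_1,\vartheta_1)$. Let $z=\sqrt y$ on $I$ and $z=0$ elsewhere. Then $\Phi\circ z$ is Lipschitz and \eqref{eq:riccati} holds, so $v$ is harmonic. The quotient $v/u\ge1$ is a nonconstant function of $\vartheta$, and it equals $1$ for $\vartheta<-\vartheta_1$.
\end{proof}

In this example $v-u$ is nonnegative and vanishes on an open set without vanishing identically. Thus Theorem~\ref{thm:main2} holds in situations where differences of solutions satisfy no Harnack inequality.

\section{Remaining problems and future directions}\label{sec:open}

\subsection{Continuity of the quotient}
The structure in Proposition~\ref{prop:counter} is not variational. We do not know whether $v/u$ extends continuously to the boundary of a uniform domain for $p$-energy forms, or even for the $p$-Laplacian in NTA domains. A related question is whether positive harmonic functions on an unbounded uniform domain that vanish on the whole boundary are proportional. Letting $r\to\infty$ in Theorem~\ref{thm:main2}~(2) shows that any two of them are comparable.

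\subsection{Inhomogeneous and nonlocal energies}
The framework of \cite{Sas2} requires neither homogeneity nor strong locality. Our proof uses homogeneity to know that $\lambda u$ is superharmonic for every $\lambda>0$. It uses locality to restrict energies to the sets $\{v>\lambda u\}$. It would be interesting to find the right form of Proposition~\ref{prop:cacc} for energies with a nonlocal part.

\end{document}
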